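\documentclass[a4paper]{article}
\usepackage[authoryear]{natbib}
\usepackage{a4wide,amsmath,amssymb,amsthm,booktabs}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\jj}{\mathbf{j}}

\begin{document}

\title{The curse of dimensionality for Breiman's random forests\\ in additive models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Breiman's random forest does not adapt to additive structure. For linear regression functions with $d$ non-zero coefficients, and for a large class of additive functions, its integrated squared error is at least $n^{-195/(d+2)-o(1)}$ with probability tending to one. This holds for every resample size, number of candidate features, node size, pruning rule and number of trees. The constant improves to $18$ for the usual numbers of candidate features, and to $6$ for bootstrap bagging in a linear model, where the bound holds on every box. A tuned forest attains $n^{-2/(d+2)}$ up to logarithms, so the best exponent is of order $1/d$. The trees use the empirical CART criterion and need not be honest. The proof rests on reading the greedy choice among random candidate features as an Ehrenfest type urn which balances the splits.
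\end{abstract}

\section{Introduction}

Breiman's random forest is best understood in additive regression models, but it has remained open whether the algorithm can exploit additivity to escape the curse of dimensionality. We prove that it cannot, however it is tuned. Along the way we obtain a tail bound for the side lengths of greedily grown cells and a uniform convergence rate for suitably stopped forests.

For Lipschitz functions of $d$ variables the minimax squared error from $n$ observations is $n^{-2/(d+2)}$ \citep{Stone1982}. It drops to $n^{-2/3}$ for additive functions \citep{Stone1985} and to $n^{-1}$ for linear ones. For the forests of \citet{Breiman2001}, which average CART trees \citep{Breiman1984}, \citet{Scornet2015} proved consistency in additive models with uniform covariates. \citet{KT2024} obtained a logarithmic rate. \citet{Chi2022} and \citet{MW2023} derived polynomial rates under a sufficient impurity decrease condition. For additive functions the exponent of \citet{MW2023} is inversely proportional to the dimension, and they consider it likely that tree-based estimators cannot avoid this.

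The closest lower bound is due to \citet{Tan2022}. They show that a single honest tree, whose partition is independent of the averaged responses, has risk at least of order $n^{-2/(d+2)}$ in an additive model. Their argument balances the bias and the variance of one partition, and there are two obstacles to using it for Breiman's forest. First, averaging can change the order of the bias \citep{AG2014}, and Mondrian forests do beat the rate $n^{-2/(d+2)}$ for smooth functions \citep{Mourtada2020}. Second, CART uses the same responses for the cuts and for the leaf values. The resulting selection effects could cancel the smoothing bias.

Other negative results concern different algorithms or different phenomena. \citet{LinJeon2006} and \citet{Klusowski2021} treat partitions that ignore the responses. \citet{CKT2022} study the pointwise error of single trees, and \citet{TKB2024} study interactions that greedy splits fail to detect. \citet{CSW2026} prove that bootstrap forests with a fixed node size are inconsistent for one covariate, and leave subsampling and growing nodes as possible remedies.

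We are not aware of an earlier dimension-dependent lower bound for Breiman's forest $\hat m_n$ in an additive model. Our main result states that
\[
\P\Big(\int_{[0,1]^p}(\hat m_n-m)^2\ge n^{-\gamma}\Big)\to1\qquad\text{for every }\gamma>\frac{195}{d+2},
\]
uniformly in the tuning parameters, where $d\le p$ is the number of additive components. The leaf values may be any numbers in the range $\pm\max_i|Y_i|$. Hence neither honesty nor hierarchical shrinkage \citep{Agarwal2022} removes the curse.

Our method starts from an idea of \citet{NRT2025}. They draw the split directions of a purely random forest from an Ehrenfest urn, which holds back a direction that has been split too often. The numbers of splits per direction then stay balanced, no cell is too long, and the Lipschitz minimax rate follows. We show that Breiman's algorithm contains such a restoring force, and we use its opposite consequence: no cell is too thin while the signal determines the cuts. By the time the noise takes over, few observations are left in a cell, and they offer too few cut positions to follow a linear trend. This argument does not look at the leaf values and so avoids both obstacles above.

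That greedy CART acts as a balancing policy for the split counts was shown by \citet{Mei2026}; see also \citet{ZJB2024} and \citet{BPS2026} on the role of balanced cells. Here we need a tail bound with an explicit exponent, for empirical splits down to the noise level. We obtain it from an exponential potential, a tool from the theory of balanced allocations \citep{PTW2015}. Uniform concentration over boxes is used as by \citet{WW2015}, and the cube root accuracy of a CART cut is familiar from \citet{BY2002}.
\medskip

Section~\ref{sec:model} describes the model and the algorithm. Section~\ref{sec:balance} contains the balance property and the upper bound. Section~\ref{sec:lower} states the lower bounds, sketches their proof and discusses the assumptions. Complete proofs are given in the supplementary material.
\medskip

We use the following \emph{notation}. A box is a product of intervals in $[0,1]^p$, with side lengths $w_l(A)$ and volume $\vol(A)$. The coordinates of $x$ are $x^{(l)}$, and $e=(1,0,\dots,0)$. We put $[n]=\{1,\dots,n\}$, $L=(\log n)^5$ and $\Lambda=(\log n)^{14}$. The constants $c,C>0$ may change from line to line. Neither they nor the meaning of ``large $n$'' depend on $x$ or on the tuning parameters.

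\section{Regression model and Breiman's random forests}\label{sec:model}

The sample $\mathcal D_n=((X_i,Y_i))_{i\in[n]}$ consists of independent copies of $(X,Y)$, where $Y=m(X)+\varepsilon$. The covariate $X$ is uniform on $[0,1]^p$ with $p$ fixed. The error $\varepsilon$ is independent of $X$, centered and sub-Gaussian, and may be zero. For some $2\le d\le p$ we assume
\begin{equation}\label{eq:model}
m(x)=\sum_{l=1}^d m_l(x^{(l)})+g(x^{(d+1)},\dots,x^{(p)}),
\end{equation}
where $m_1,\dots,m_d\in C^1([0,1])$ are non-constant and $g$ is bounded and measurable.

A tree is grown from $r\in[n]$ observations, drawn with or without replacement. Let $W_i$ be the number of times observation $i$ is drawn, and $W=(W_i)_{i\in[n]}$. For a box $A$ put
\[
N(A)=\sum_iW_i\I\{X_i\in A\},\qquad \bar Y(A)=\frac1{N(A)}\sum_iW_iY_i\I\{X_i\in A\},\qquad v(A)=r\,\vol(A).
\]
A cut in direction $l$ with threshold $z$ divides $A$ into $A^-=A\cap\{x^{(l)}\le z\}$ and $A^+=A\setminus A^-$. Its \emph{relative position} is $s=\vol(A^-)/\vol(A)$ and its \emph{score} is
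\[
\hat G(A,l,s)=\frac{\sqrt{N(A^-)N(A^+)}}{N(A)}\,\big|\bar Y(A^-)-\bar Y(A^+)\big|,
\]
taken to be zero if one part is empty. The squared score is the impurity decrease of CART. Given a minimal leaf size $k\ge1$, the cut is \emph{admissible} if $N(A^\pm)\ge k$ and $z$ is the midpoint of two consecutive distinct $l$-th coordinates of resampled points in $A$.

The \emph{full tree} starts from $[0,1]^p$. In every cell a set of $q\in[p]$ candidate directions is drawn uniformly and independently. The cell is split by the admissible cut with the largest score in these directions, and it is a leaf if there is no such cut. Ties are resolved by a fixed order of directions and thresholds.

By a \emph{tree estimator} we mean any measurable estimator that is constant on the leaves of a pruned version of the full tree and is bounded in absolute value by $\max_i|Y_i|$. The pruning and the leaf values may depend on the data in an arbitrary way. This covers all rules that stop according to node size, depth, number of leaves or impurity decrease, as well as cost-complexity pruning. The \emph{forest} $\hat m_n$ is the average of $B$ tree estimators with independent resamples and candidate sets. For $B=\infty$ it is the conditional expectation of a tree estimator given $\mathcal D_n$.

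Breiman's algorithm uses the leaf values $\bar Y(A)$. Its usual defaults are the bootstrap with $r=n$ and $q\approx p/3$, and $q=p$ gives bagging. The parameters $r,q,k,B$ may depend on $n$.

\section{Self-balancing of greedy splits}\label{sec:balance}

Within a cell, rank the $p$ directions by their best admissible score. A direction with exactly $i$ directions above it is the best candidate with probability
\begin{equation}\label{eq:rank}
\pi_i=\binom{p-1-i}{q-1}\Big/\binom pq,\qquad\text{and}\qquad (p-1)\pi_{i+1}\le(p-q)\pi_i .
\end{equation}
As long as the signal dominates, the best score in a direction $l\le d$ is of order $w_l(A)$. A direction that has been split often therefore loses rank and becomes less likely. This plays the role of the urn of \citet{NRT2025}.

Fix non-empty compact intervals $H_1,\dots,H_d\subset[0,1]$ such that $m_l'$ has no zero in $H_l$. For a point $x$ with $x^{(l)}\in H_l$ for all $l\le d$, let $A_0\supset A_1\supset\cdots$ be the cells of the full tree that contain $x$. Call a cell \emph{informative} if
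\[
v(A)\,w_1(A)^2\ge\Lambda,
\]
and let $T$ be the first index such that $A_T$ is a leaf or is not informative. We call a pair $(a,\theta)\in(0,\infty)^2$ \emph{balancing} if one of the following holds:
\[
\text{(B1)}\quad\theta=\frac{2^a-1}{(d+2)\log2};\qquad\qquad
\text{(B2)}\quad\theta=\frac a{d+2}\quad\text{and}\quad2^\theta(p-q)\le p-1 .
\]
Lemma~\ref{lem:conc} provides an event $\mathcal E$, determined by $\mathcal D_n$ and $W$, whose complement has probability smaller than any power of $n$.

\begin{prop}[Balance of greedy splits]\label{prop:balance}
Let $(a,\theta)$ be balancing and $\delta>0$. For large $n$ we have on $\mathcal E$
\[
\P\big(w_1(A_T)\le y\mid\mathcal D_n,W\big)\le n^{\theta+\delta}y^a\qquad\text{for all }y>0 .
\]
\end{prop}

Section~\ref{sec:proofs3} contains the proof. Under (B2) the side length $w_1(A_T)$ is rarely much smaller than $n^{-1/(d+2)}$, and the tail gets lighter as $q$ grows. Condition (B1) gives a weaker bound of binomial type, which is available for every $q$.

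The same mechanism yields an upper bound.

\begin{theorem}[Uniform rate of a tuned forest]\label{thm:upper}
Let $g$ be constant and let $m_1',\dots,m_d'$ have no zeros in $[0,1]$. Choose $q=p$, $r=n$ and $k=1$, split a cell if and only if $N(A)\ge n^{2/(d+2)}\Lambda$, and use the leaf values $\bar Y(A)$. Then, for every $B$,
\[
\E\Big[\sup_{x\in[0,1]^p}|\hat m_n(x)-m(x)|^2\Big]\le C\,n^{-2/(d+2)}(\log n)^{14}.
\]
\end{theorem}

This is also proved in Section~\ref{sec:proofs3}. The rate is the one for general Lipschitz functions of $d$ variables. We now show that no tuning improves its exponent by more than a universal factor.

\section{Lower bounds}\label{sec:lower}

\begin{theorem}[Lower bound for all tuning parameters]\label{thm:main}
Assume $m_1'(0)\ne0$. Let $\gamma>195/(d+2)$, or let $\gamma>18/(d+2)$ and
\begin{equation}\label{eq:qcond}
2^{6/(d+2)}(p-q)\le p-1 .
\end{equation}
There are $\kappa>0$ and $n_0$, depending only on $\gamma$, $m$, $p$ and the law of $\varepsilon$, such that for $n\ge n_0$ every forest from Section~\ref{sec:model} satisfies
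\[
\P\Big(\int_{[0,1]^p}(\hat m_n-m)^2\ge n^{-\gamma}\Big)\ge1-n^{-\kappa}.
\]
\end{theorem}

\begin{proof}[Sketch of the proof]
Let $q=p$ and ignore logarithms. Up to time $T$ the cuts are central. At time $T$ the cell has width about $y=n^{-1/(d+2)}$ or more, and hence at most about $y^{-2}$ observations. A later threshold within distance $\eta$ of the face $\{x^{(1)}=0\}$ is the midpoint of two of these observations, and both must be within $2\eta$ of the face. This has probability at most about $(\eta y^{-3})^2$. For $\eta\ll y^6$ this is much smaller than $\eta$, so the forest is almost flat across a strip of width $\eta$, while $m$ changes by order $\eta$. The squared error on the strip is therefore of order $\eta^3$ at least. For $q<p$, Proposition~\ref{prop:balance} controls the trees with thinner cells.
\end{proof}

The details are in Section~\ref{sec:proofs4}. Condition \eqref{eq:qcond} holds if $q=p$, if $p=d$ and $q\ge6$, and if $q\ge p/3$ and $d\ge12$.

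For the bootstrap and for proportional subsampling the exponent is smaller, and the error is present throughout the cube. The reason is that all trees then draw their late cuts from a small common pool of positions.

\begin{theorem}[Local lower bound for bootstrap forests]\label{thm:local}
Let $m_1$ be affine and $r\ge\rho n$ for a fixed $\rho>0$. Let $U=U_1\times\dots\times U_p$ be a box of positive volume such that $m_l$ is non-constant on the interior of $U_l$ for all $l\le d$. If $(a,\theta)$ is balancing with $a>3$, and $\gamma>6\theta/(a-3)$, then there is $\kappa>0$ such that for large $n$ every such forest satisfies
\[
\P\Big(\int_U(\hat m_n-m)^2\ge n^{-\gamma}\Big)\ge1-n^{-\kappa}.
\]
\end{theorem}

The proof is again in Section~\ref{sec:proofs4}. We summarize the consequences for the simplest model.

\begin{cor}[Linear model]\label{cor:linear}
Let $m(x)=\beta_0+\sum_{l=1}^d\beta_lx^{(l)}$ with $\beta_1,\dots,\beta_d\ne0$. For a class of forests let $\gamma^*$ be the supremum of all $\gamma$ such that some sequence in the class has $\E\int(\hat m_n-m)^2=\mathcal O(n^{-\gamma})$. Then $\gamma^*\ge2/(d+2)$ for each class below, and $\gamma^*$ is bounded above as follows.
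\begin{center}
\begin{tabular}{llc}
\toprule
Resample size & Candidate directions & Upper bound for $\gamma^*$\\
\midrule
arbitrary & arbitrary & $195/(d+2)$\\
arbitrary & $q$ satisfies \eqref{eq:qcond} & $18/(d+2)$\\
$r\ge\rho n$ & $q\ge p/3$, where $p\ge18$ and $d\ge5$ & $6/(d-4)$\\
$r\ge\rho n$ & $q=p$ & $6/(d+2)$\\
\bottomrule
\end{tabular}
\end{center}
\end{cor}

\begin{proof}
Each class contains the forest of Theorem~\ref{thm:upper}. The first two rows follow from Theorem~\ref{thm:main}. For the third apply Theorem~\ref{thm:local} with $(a,\theta)=((d+2)/2,1/2)$, which satisfies (B2) because $2\sqrt2\,p/3\le p-1$ for $p\ge18$. For the fourth use (B2) and let $a\to\infty$.
\end{proof}

Thus bootstrap bagging misses the parametric rate for all $d\ge5$. For $d\ge8$ it misses even the nonparametric additive rate $n^{-2/3}$, although the true function is linear. With $q\ge p/3$ and $p\ge18$ the latter happens for $d\ge14$.

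\begin{cor}[Data-driven tuning]
The lower bounds of Theorems~\ref{thm:main} and~\ref{thm:local} hold with probability tending to one if the tuning parameters are selected in any data-dependent way from a deterministic list of $n^{o(1)}$ combinations that satisfy the respective assumptions.
\end{cor}

\begin{proof}
Take a union bound over the list.
\end{proof}

We close with comments on the assumptions. Uniform covariates and Gaussian errors form the setting of \citet{Scornet2015}. The function $g$ is unrestricted apart from boundedness, so interactions among further covariates do not help the forest. The derivatives $m_l'$ may vanish and change sign. By symmetry, Theorem~\ref{thm:main} needs only one component with non-zero slope at one end of $[0,1]$. Midpoint thresholds, which are the standard convention, are used in both lower bounds. Our results do not cover boosting or linear models in the leaves.

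We determine the order of $\gamma^*$ in $d$, but not the limit of $d\gamma^*$. In particular, the lower bounds are of interest only when their exponents are below one, and we do not know whether a forest can improve on the constant $2$ of Theorem~\ref{thm:upper}.

\appendix
\clearpage
\begin{center}
{\Large\bf Supplementary material}
\end{center}

Section~\ref{sec:strategy} collects the auxiliary results. The lower bounds are proved in Section~\ref{sec:proofs4}, the results of Section~\ref{sec:balance} in Section~\ref{sec:proofs3}, and the auxiliary results in Sections~\ref{sec:aux} and~\ref{sec:conc}.

\section{Proofs}

\subsection{Proof strategy and auxiliary results}\label{sec:strategy}

For $\eta>0$ let $\mathrm{Sep}(x)$ be the event that $x$ and $x+\eta e$ lie in different leaves of the full tree. On this event some cell $A_t$ containing $x$ is cut in direction $1$ at a threshold in $[x^{(1)},x^{(1)}+\eta)$. The first lemma reduces both lower bounds to an estimate of its probability.

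\begin{lemma}\label{lem:reduction}
Fix $\lambda,\kappa>0$. Let $V$ be a measurable set such that $V$ and $V+\eta e$ lie in $[0,1]^p$ and $|m(x+\eta e)-m(x)|\ge\lambda\eta$ on $V$. Suppose that for each $x\in V$ there is an event $F(x)$, determined by $\mathcal D_n$, with
\[
\P(F(x))\le n^{-\kappa}\qquad\text{and}\qquad\P(\mathrm{Sep}(x)\setminus F(x))\le\eta n^{-\kappa}.
\]
Then for large $n$, with probability at least $1-n^{-\kappa/2}$,
\[
\int_{V\cup(V+\eta e)}(\hat m_n-m)^2\ge\lambda^2\eta^2\vol(V)/32 .
\]
\end{lemma}

Let $\bar m(A)$ be the average of $m$ over $A$, and define the population score
\[
G(A,l,s)=\sqrt{s(1-s)}\,|\bar m(A^-)-\bar m(A^+)|.
\]

\begin{lemma}\label{lem:conc}
There is an event $\mathcal E$, determined by $\mathcal D_n$ and $W$, such that $\P(\mathcal E^c)=\mathcal O(n^{-K})$ for every $K$, uniformly in $r$, and such that the following holds on $\mathcal E$. No two observations share a coordinate value, $\max_iW_i\le\log n$, $\max_i|Y_i|\le\log n$, and for all boxes and all cuts
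\begin{gather}
|N(A)-v(A)|+\Big|\sum_iW_iY_i\I\{X_i\in A\}-v(A)\bar m(A)\Big|\le\sqrt{Lv(A)}+L,\label{eq:conc}\\
|\hat G(A,l,s)-G(A,l,s)|\le(\log n)^4v(A)^{-1/2}.\label{eq:score}
\end{gather}
\end{lemma}

Since $\sqrt{Lv}\le(L+v)/2$, inequality \eqref{eq:conc} implies
\begin{equation}\label{eq:count}
N(A)\le2v(A)+2L\qquad\text{and}\qquad v(A)\le2N(A)+3L .
\end{equation}
The next two lemmas describe the cuts in cells with a strong signal.

\begin{lemma}\label{lem:central}
There are constants $0<c_0\le C_0$ and $\tau\in(0,1/2)$, and for each $\delta\in(0,1)$ a number $w_\delta\in(0,1)$, such that the following holds on $\mathcal E$ for large $n$. Let $l\le d$ and let $A$ be a box whose $l$-th side meets $H_l$, with
\[
v(A)w_l(A)^2\ge\Lambda\qquad\text{and}\qquad v(A)\ge4k/\tau .
\]
Then every direction has an admissible cut. The best admissible cut in direction $l$ has score in $[c_0w_l(A),C_0w_l(A)]$ and relative position $s\in[\tau,1-\tau]$. If $w_l(A)\le w_\delta$, then $s$ and $1-s$ lie in $[2^{-1-\delta},2^{-1+\delta}]$.
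\end{lemma}

We put $\Gamma=2C_0/c_0$.

\begin{lemma}\label{lem:precise}
Let $m_1$ be affine. On $\mathcal E$ and for large $n$, if an informative box $A$ has an admissible cut in direction $1$, then the best one satisfies
\[
|s-\tfrac12|\le C\Big(\frac{L}{v(A)w_1(A)^2}\Big)^{1/3}.
\]
\end{lemma}

Finally, we cover data-dependent cells by deterministic ones. Write a box containing $x$ as $I\times A'$, where $I$ is its first side and $A'$ is its \emph{cross-section}. For $\jj=(j_2,\dots,j_p)\in\mathbb N_0^{p-1}$ put $|\jj|=\sum_lj_l$ and
\[
Q_\jj=\prod_{l=2}^p[x^{(l)}-2^{-j_l},x^{(l)}+2^{-j_l}],\qquad\text{so that}\qquad\vol(Q_\jj)=2^{p-1-|\jj|}.
\]
Choosing $j_l$ with $2^{-j_l-1}<w_l\le2^{-j_l}$ gives an index $\jj$ with
\begin{equation}\label{eq:cover}
A'\subset Q_\jj\qquad\text{and}\qquad 2^{-|\jj|}\le2^{p-1}\vol(A').
\end{equation}
At most $(j+1)^{p-2}$ indices satisfy $|\jj|=j$. Hence for $\sigma\ge1/n$ and $b\in\{1,2\}$,
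\begin{equation}\label{eq:sum}
\sum_{\jj:\,2^{-|\jj|}\le\sigma}2^{-b|\jj|}\le C\sigma^b(\log n)^p .
\end{equation}

\subsection{Proofs for Section~\ref{sec:lower}}\label{sec:proofs4}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove the claim for any $\gamma>9\theta/(a-3)$, where $(a,\theta)$ is balancing and $3<a\le6$. This suffices. Under (B1) with $a=4$ the threshold equals $135/((d+2)\log2)<195/(d+2)$. Under \eqref{eq:qcond} we may use (B2) with $a=6$, and the threshold equals $18/(d+2)$.

Choose $\gamma'$ with $9\theta/(a-3)<\gamma'<\gamma$ and put $\eta=n^{-\gamma'/3}$. Choose the intervals $H_l$ of positive length, with $H_1=[0,h]$, and set
\[
V=[0,\eta]\times H_2\times\dots\times H_d\times[0,1]^{p-d}.
\]
For large $n$ we have $2\eta\le h$, so that $|m(x+\eta e)-m(x)|\ge\lambda\eta$ on $V$ with $\lambda=\min_{H_1}|m_1'|$.

Fix $x\in V$ and suppose that $\mathrm{Sep}(x)$ occurs through a cut of $A_t$. Its threshold lies in $[x^{(1)},2\eta)$. If $t<T$, then $w_1(A_T)\le w_1(A_{t+1})\le2\eta$. If $t\ge T$, then $A_T$ is not a leaf and therefore not informative. Moreover, the threshold is the midpoint of the first coordinates of two distinct resampled points of $A_T$, and both coordinates lie in $[0,4\eta]$.

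For $i\in\mathbb N_0$ let $F_i$ be the event that, for some $\jj$ with $2^{-|\jj|}\le\sigma_i:=2^{p+2}8^i\Lambda/r$, the set $[0,4\eta]\times Q_\jj$ contains two distinct resampled points. If $A_T$ is not informative and $2^{-i-1}<w_1(A_T)\le2^{-i}$, then its cross-section has volume less than $8^{i+1}\Lambda/r$. So \eqref{eq:cover} yields
\[
\mathrm{Sep}(x)\subset\{w_1(A_T)\le2\eta\}\cup\bigcup_{i:\,2^{-i}\ge2\eta}\big(F_i\cap\{w_1(A_T)\le2^{-i}\}\big).
\]
Given $W$, there are at most $r$ distinct resampled points, and they are independent and uniform. By \eqref{eq:sum},
\[
\P(F_i)\le\sum_{\jj:\,2^{-|\jj|}\le\sigma_i}\big(4r\eta\,\vol(Q_\jj)\big)^2\le C(\log n)^p\Lambda^2(8^i\eta)^2 .
\]
Let $\delta>0$. Since $\min\{1,u^2\}\le u^{a/3}$ for $a\le6$, we get $\P(F_i)\le n^\delta(8^i\eta)^{a/3}$ for large $n$.

The events $F_i$ and $\mathcal E$ are determined by $\mathcal D_n$ and $W$. Proposition~\ref{prop:balance} therefore gives
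\[
\P(\mathrm{Sep}(x)\cap\mathcal E)\le n^{\theta+\delta}(2\eta)^a+\sum_{i:\,2^{-i}\ge2\eta}n^{\theta+2\delta}2^{-ia}(8^i\eta)^{a/3}\le n^{\theta+3\delta}\eta^{a/3}
\]
for large $n$, because the sum has $\mathcal O(\log n)$ equal terms. Now $n^\theta\eta^{a/3-1}=n^{\theta-\gamma'(a-3)/9}$ is a negative power of $n$. With $\delta$ small and Lemma~\ref{lem:conc} we obtain $\P(\mathrm{Sep}(x))\le\eta n^{-\kappa}$ for some $\kappa>0$. Lemma~\ref{lem:reduction} with $F(x)=\emptyset$ bounds the integrated squared error from below by $c\eta^3=cn^{-\gamma'}\ge n^{-\gamma}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Choose $\gamma'$ with $6\theta/(a-3)<\gamma'<\gamma$. Put $y=n^{-\gamma'/6}$ and $\eta=y^3n^{-2\kappa}$, where $\kappa>0$ is so small that
\begin{equation}\label{eq:kappa}
\gamma'+4\kappa<\gamma\qquad\text{and}\qquad\theta+5\kappa\le\gamma'(a-3)/6 .
\end{equation}
For $l\le d$ choose $H_l$ of positive length in the interior of $U_l$. We consider points $x$ with $x^{(l)}\in H_l$ for $l\le d$, and we argue on $\mathcal E$.

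\emph{Step 1: Cuts before time $T$ are nearly dyadic.} Let $A^{(0)},A^{(1)},\dots$ be those cells $A_t$ with $t<T$ that are split in direction $1$. Write $w^{(i)}=w_1(A^{(i)})$ and $v^{(i)}=v(A^{(i)})$. Let $\Delta_i$ be the distance of the threshold from the center of the first side of $A^{(i)}$. Lemma~\ref{lem:precise} gives $\Delta_j\le C(Lw^{(j)}/v^{(j)})^{1/3}$. The ratio $v^{(j)}/w^{(j)}$ is $r$ times the volume of the cross-section, so it is non-increasing in $j$. As $A^{(i)}$ is informative, we get for all $j\le i$
\[
\Delta_j\le C\big(Lw^{(i)}/v^{(i)}\big)^{1/3}\le Cw^{(i)}(L/\Lambda)^{1/3}=Cw^{(i)}(\log n)^{-3}.
\]
In particular, $w^{(i+1)}/w^{(i)}=\frac12+\mathcal O((\log n)^{-3})$. Informative cells have $w_1\ge n^{-1/3}$. Hence $i=\mathcal O(\log n)$ and $w^{(i)}\le2^{-i+1}$.

By induction on $i$, the endpoints of the first side of $A^{(i)}$ are within $\Delta_0+\dots+\Delta_{i-1}$ of those of a dyadic interval of length $2^{-i}$. So the threshold in $A^{(i)}$ is within
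\[
\Delta_0+\dots+\Delta_i\le C_12^{-i}(\log n)^{-2}
\]
of the grid $2^{-i-1}\mathbb Z$, for some constant $C_1$.

Let $H_1'$ be the set of points in $H_1$ whose distance from $2^{-i-1}\mathbb Z$ exceeds $\eta+C_12^{-i}(\log n)^{-2}$ for every $i\ge0$ with $2^{-i}\ge y/2$. The removed set has length $\mathcal O(\eta/y+1/\log n)=o(1)$. Thus
\[
V=H_1'\times H_2\times\dots\times H_d\times U_{d+1}\times\dots\times U_p
\]
is a deterministic set with $\vol(V)\ge c$, and $V\cup(V+\eta e)\subset U$ for large $n$. If $x\in V$ and $w_1(A_T)>y$, then every $A^{(i)}$ has $2^{-i}>y/2$. Hence no cut before time $T$ separates $x$ from $x+\eta e$.

\emph{Step 2: Later cuts come from a small pool.} Suppose that $w_1(A_T)>y$ and that a cut of $A_t$ with $t\ge T$ separates $x$ from $x+\eta e$. Then $A_T$ is not informative, so the cross-section $A'$ of $A_t$ has volume less than $\Lambda/(ry^3)$. The threshold is the midpoint of two values $X_i^{(1)}<X_{i'}^{(1)}$ with $X_i,X_{i'}\in A_t$. The slab $(X_i^{(1)},X_{i'}^{(1)})\times A'$ contains no resampled point. By \eqref{eq:count},
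\[
r\big(X_{i'}^{(1)}-X_i^{(1)}\big)\vol(A')\le3L .
\]
In view of \eqref{eq:cover} the following event $F(x)$ occurs. There are $\jj$ with $2^{-|\jj|}\le\sigma:=2^{p-1}\Lambda/(ry^3)$ and distinct $i,i'\in[n]$ such that $X_i,X_{i'}\in[0,1]\times Q_\jj$,
\[
|X_i^{(1)}-X_{i'}^{(1)}|\le2^{p+1+|\jj|}L/r\qquad\text{and}\qquad\tfrac12\big(X_i^{(1)}+X_{i'}^{(1)}\big)\in[x^{(1)},x^{(1)}+\eta].
\]
This event is determined by $\mathcal D_n$ alone. A union bound, \eqref{eq:sum} and $r\ge\rho n$ give, for large $n$,
\[
\P(F(x))\le C\sum_{\jj:\,2^{-|\jj|}\le\sigma}n^2\,4^{-|\jj|}\,\eta\,\frac{2^{|\jj|}L}r\le C\,\frac{n^2}{r^2}\,L\Lambda(\log n)^p\,\frac\eta{y^3}\le n^{-\kappa}.
\]

\emph{Step 3: Conclusion.} For $x\in V$ we have shown $(\mathrm{Sep}(x)\cap\mathcal E)\setminus F(x)\subset\{w_1(A_T)\le y\}$. Proposition~\ref{prop:balance} with $\delta=\kappa$ and \eqref{eq:kappa} imply
\[
\P(\mathrm{Sep}(x)\setminus F(x))\le\P(\mathcal E^c)+n^{\theta+\kappa}y^a\le\P(\mathcal E^c)+\eta n^{-2\kappa}\le\eta n^{-\kappa}.
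\]
Lemma~\ref{lem:reduction} with $\lambda=|m_1'|$ yields the lower bound $c\eta^2=cn^{-\gamma'-4\kappa}\ge n^{-\gamma}$.
\end{proof}

\subsection{Proofs for Section~\ref{sec:balance}}\label{sec:proofs3}

\begin{proof}[Proof of Proposition~\ref{prop:balance}]
We may assume $\delta<1$. Condition on $\mathcal D_n$ and $W$, and suppose that $\mathcal E$ occurs. The only remaining randomness lies in the candidate sets along the path, which are independent and uniform.

\emph{Step 1: Removing the leaf size.} Call a cell \emph{regular} if it is informative and $v(A)\ge4k/\tau$. Let $T'$ be the first index of a cell that is not regular. By Lemma~\ref{lem:central} regular cells are not leaves, so $T'\le T$.

If $T'<T$, then $\Lambda\le v(A_{T'})<4k/\tau$, and hence $k\ge3L$. As $N(A_T)\ge k$, inequality \eqref{eq:count} gives $v(A_T)\ge k/6$. Therefore
\[
w_1(A_T)/w_1(A_{T'})\ge v(A_T)/v(A_{T'})\ge\tau/24 .
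\]
If $T'\ge1$, we also have $w_1(A_{T'})\ge\tau w_1(A_{T'-1})$. In all cases
\[
w_1(A_T)\ge\frac{\tau^2}{24}\min_{t<T'}w_1(A_t),
\]
where an empty minimum equals one. Since $\delta$ is arbitrary, it suffices to prove
\begin{equation}\label{eq:goal}
\P\Big(\min_{t<T'}w_1(A_t)\le y\Bigm|\mathcal D_n,W\Big)\le C_\delta\,n^{\theta+C\delta}y^a
\end{equation}
with $C$ independent of $\delta$. For $y\ge w_\delta$ this is trivial, so let $y<w_\delta$.

\emph{Step 2: The potential.} Let $t_0$ be the first index with $w_1(A_{t_0})\le w_\delta$. The event in \eqref{eq:goal} requires $t_0<T'$, and then $w_1(A_{t_0})>\tau w_\delta$. For $t_0\le t\le T'$ define the levels
\[
u_1=\log_2\frac1{w_1(A_t)}\qquad\text{and}\qquad u_l=\log_2\frac1{w_l(A_t)}+b_l,\quad2\le l\le d .
\]
Here $b_l$ counts the splits in direction $l$ among $A_{t_0},\dots,A_{t-1}$ that were made in cells with $w_l>w_\delta$. In such a cell $w_l>w_1$, so Lemma~\ref{lem:central} applies and the split multiplies $w_l$ by at most $1-\tau$. Thus $b_l\le C_\delta$.

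Let $t_0\le t<T'$ and let
\[
R=\{l\in\{2,\dots,d\}:u_l\le u_1-\log_2\Gamma\}
\]
be the set of \emph{lagging} directions. Each $l\in R$ has $w_l\ge\Gamma w_1$. Lemma~\ref{lem:central} thus gives three facts:
\begin{itemize}
\item every lagging direction is ranked above direction $1$;
\item a split in a lagging direction $l$ raises $u_l$ by at least $1-\delta$;
\item a split in direction $1$ raises $u_1$ by an amount in $[1-\delta,1+\delta]$.
\end{itemize}
About the other splits we use only that they leave $u_1$ unchanged and decrease no level. Define
\[
\Phi=2^{(a-\theta(d+2))u_1}\prod_{l=2}^d(1+\phi_l),\qquad\phi_l=\delta\,\Gamma^{-\theta}2^{\theta(u_1-u_l)},\qquad\mu_l=\frac{\phi_l}{1+\phi_l}\in(0,1).
\]
Raising $u_l$ by one, for $l\ge2$, multiplies $\Phi$ by
\[
f_l=1-\mu_l(1-2^{-\theta}).
\]
Raising $u_1$ by one multiplies it by $2^{a-\theta(d+2)}\prod_{l=2}^d(1+\mu_l(2^\theta-1))$. Put
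\[
f_1=2^{a-\theta(d+2)}\prod_{l\in R}\big(1+\mu_l(2^\theta-1)\big).
\]
For $l\notin R$ we have $\mu_l\le\delta$. Further, $\log\Phi$ is non-increasing in $u_2,\dots,u_d$ and is Lipschitz in the levels with a constant depending only on $a,\theta,d$. So there is $C_2$, independent of $\delta$, such that a split in a direction $l\in R\cup\{1\}$ multiplies $\Phi$ by at most $2^{C_2\delta}f_l$. No other split increases $\Phi$.

\emph{Step 3: The drift.} Let $P_l$ be the conditional probability that $A_t$ is split in direction $l$. We claim that
\begin{equation}\label{eq:drift}
P_1(f_1-1)\le\sum_{l\in R}P_l(1-f_l).
\end{equation}
Both sides are affine in each $\mu_l$. It therefore suffices to check \eqref{eq:drift} when $\mu_l=1$ on a subset $R'\subset R$ and $\mu_l=0$ on $R\setminus R'$. Let $j\le d-1$ be the size of $R'$.

Put $\varrho=1$ under (B1) and $\varrho=2^\theta$ under (B2). Then \eqref{eq:rank} gives $\pi_i\ge\varrho\,\pi_{i+1}$. The members of $R'$ occupy distinct ranks above direction $1$, so $\sum_{l\in R'}P_l\ge P_1\sum_{i=1}^j\varrho^i$. It remains to verify
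\begin{equation}\label{eq:star}
2^{a-\theta(d+2-j)}-1\le(1-2^{-\theta})\sum_{i=1}^j\varrho^i,\qquad0\le j\le d-1 .
\end{equation}
Under (B2) both sides equal $2^{\theta j}-1$. Under (B1) the left side is convex in $j$ and the right side is linear, so only the endpoints matter. For $j=0$ we use $\theta(d+2)=(2^a-1)/\log2\ge a$. For $j=d-1$, multiplying \eqref{eq:star} by $2^{3\theta}$ turns it into
\[
2^a\le2^{3\theta}+(d-1)2^{2\theta}(2^\theta-1).
\]
The right side is at least $1+(d+2)\theta\log2=2^a$. This proves \eqref{eq:drift}.

\emph{Step 4: Conclusion.} Let $\nu_t$ count the splits among $A_{t_0},\dots,A_{t-1}$ that were made in direction $1$ or in a direction lagging at that time. By Steps 2 and 3, the process
\[
Z_t=2^{-C_2\delta\nu_t}\,\Phi,
\]
started at $t_0$ and stopped at $T'$, is a non-negative supermartingale. At time $t_0$ the level $u_1$ is bounded and all levels are non-negative, so $Z_{t_0}\le C_\delta$.

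Let $t_0\le t<T'$. Each split counted by $\nu_t$ multiplies the volume by at most $1-\tau$, and $\vol(A_t)\ge1/n$. Hence $\nu_t\le C\log n$ with $C$ independent of $\delta$. Since $A_t$ is informative, $nw_1^3w_2\cdots w_d\ge1$, which gives $3u_1+\sum_{l=2}^du_l\le\log_2n+C_\delta$. Using $1+\phi_l\ge\phi_l$ we find
\[
Z_t\ge c_\delta\,n^{-C\delta}\,2^{au_1-\theta(3u_1+\sum_{l=2}^du_l)}\ge c_\delta\,n^{-\theta-C\delta}\,w_1(A_t)^{-a}.
\]
The maximal inequality for non-negative supermartingales now yields \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Take $H_l=[0,1]$ and $M=n^{2/(d+2)}\Lambda$. Consider one tree on $\mathcal E$. Let $w_{\min}$ and $w_{\max}$ be the smallest and the largest of $w_1,\dots,w_d$. We show by induction that every cell satisfies
\begin{equation}\label{eq:round}
w_l=1\text{ for }l>d,\qquad w_{\max}\le(\Gamma/\tau)\,w_{\min},\qquad v(A)\ge\tau M/3 .
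\end{equation}
This holds at the root. Let $A$ satisfy \eqref{eq:round} and $N(A)\ge M$. By \eqref{eq:count} we have $v(A)\ge M/3$, and hence
\[
v(A)w_{\min}^2\ge c\,v(A)^{1+2/d}n^{-2/d}\ge c\Lambda^{1+2/d}\ge\Lambda .
\]
So Lemma~\ref{lem:central} applies to all $l\le d$. For $l>d$ the population score vanishes, and by \eqref{eq:score} the empirical score is at most $w_{\min}(\log n)^{-3}$. Thus the chosen direction satisfies $l\le d$ and $w_l\ge w_{\max}/\Gamma$, and the relative position lies in $[\tau,1-\tau]$. Both children inherit \eqref{eq:round}.

A leaf has $N(A)<M$ and so $v(A)\le3M$. For all $x\in A$, \eqref{eq:conc} and \eqref{eq:round} give
\[
|\bar Y(A)-m(x)|^2\le CL/M+C(M/n)^{2/d}\le Cn^{-2/(d+2)}\Lambda .
\]
Outside $\mathcal E$ the error is at most $\max_i|Y_i|+\sup|m|$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:conc} this contributes $\mathcal O(n^{-1})$ to the expectation. Jensen's inequality transfers the bound from the tree to the forest.
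\end{proof}

\subsection{Proofs of the auxiliary results}\label{sec:aux}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Let $\hat\pi(x)$ be the fraction of the $B$ full trees for which $\mathrm{Sep}(x)$ occurs. For $B=\infty$ put $\hat\pi(x)=\P(\mathrm{Sep}(x)\mid\mathcal D_n)$. Pruning creates no new cuts, so
\[
|\hat m_n(x+\eta e)-\hat m_n(x)|\le2\hat\pi(x)\max_i|Y_i| .
\]
Call $x\in V$ bad if $\hat\pi(x)>\lambda\eta/(4\log n)$. Since $F(x)$ is determined by $\mathcal D_n$, the expectation of $\hat\pi(x)\I\{F(x)^c\}$ equals $\P(\mathrm{Sep}(x)\setminus F(x))$. By Markov's inequality, $x$ is bad with probability at most $Cn^{-\kappa}\log n$. By Fubini's theorem and Markov's inequality again, with probability at least $1-n^{-\kappa/2}$ the bad points fill at most half of $V$ and $\max_i|Y_i|\le\log n$.

On this event $f=\hat m_n-m$ satisfies $|f(x+\eta e)-f(x)|\ge\lambda\eta/2$ at every $x\in V$ that is not bad. At these points $f(x)^2+f(x+\eta e)^2\ge\lambda^2\eta^2/8$. Integration gives $2\int_{V\cup(V+\eta e)}f^2\ge\lambda^2\eta^2\vol(V)/16$.
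\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:central}]
Let $I$ be the closure of the $l$-th side of $A$ and $w$ its length. Let $\xi_-$ and $\xi_+$ be uniform on the two parts into which the cut divides $I$. By \eqref{eq:model},
\[
\bar m(A^+)-\bar m(A^-)=\E\int_{\xi_-}^{\xi_+}m_l'(u)\,du,\qquad\text{while}\qquad\E[\xi_+-\xi_-]=w/2 .
\]
The mean value theorem provides $\xi\in I$ with
\begin{equation}\label{eq:pop}
G(A,l,s)=\tfrac12\,w\sqrt{s(1-s)}\,|m_l'(\xi)| .
\end{equation}
Thus $G^*=\max_sG(A,l,s)\le Cw$. For $h\in I\cap H_l$, uniform continuity of $m_l'$ gives
\begin{equation}\label{eq:small}
G(A,l,s)/w=\tfrac12\sqrt{s(1-s)}\,|m_l'(h)|+o(1)\qquad\text{as }w\to0,
\end{equation}
uniformly in $s$, $I$ and $h$.

We claim that $G^*\ge2c_0w$ for some $c_0>0$. For small $w$ this follows from \eqref{eq:small}. The remaining intervals form a compact family on which $G^*$ is continuous. It is also positive there, because $G^*=0$ would force $m_l$ to be constant on $I$, contradicting $m_l'(h)\ne0$. By \eqref{eq:pop} there is $\tau\in(0,1/2)$ such that $G(A,l,s)\ge c_0w$ implies $s\in[\tau,1-\tau]$.

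A cut in any direction with $s\in[\tau,1-\tau]$ has $v(A^\pm)\ge\max\{4k,\tau\Lambda\}$, and so $N(A^\pm)\ge k$ by \eqref{eq:count}. Hence some admissible cut divides the resampled points in the same way and has the same empirical score. This applies in particular to a maximizer of $G(A,l,\cdot)$. By \eqref{eq:score}, $|\hat G-G|\le w(\log n)^{-3}$. So the best admissible cut $\hat s$ in direction $l$ satisfies
\[
|\hat G(A,l,\hat s)-G^*|\le w(\log n)^{-3}\qquad\text{and}\qquad G(A,l,\hat s)\ge G^*-2w(\log n)^{-3}.
\]
This gives the bounds on the score and $\hat s\in[\tau,1-\tau]$. The last assertion follows from the second inequality and \eqref{eq:small}, since $|m_l'|$ is bounded away from zero on $H_l$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:precise}]
Let $\beta$ be the slope of $m_1$. Replacing $Y$ by $-Y$ if necessary, assume $\beta>0$. Write $v=v(A)$, $w=w_1(A)$ and $\zeta=L/(vw^2)\le(\log n)^{-9}$. The population score is $G(s)=\frac12\beta w\sqrt{s(1-s)}$.

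Let $s_0$ be the position of a midpoint cut that minimizes $|N(A^-)-N(A^+)|$. This cut is admissible, because some cut is. It satisfies $|N(A^-)-N(A^+)|\le\max_iW_i\le\log n$, so \eqref{eq:conc} gives $|s_0-\frac12|\le C\sqrt\zeta$. Let $s_1$ be the position of the best admissible cut. By \eqref{eq:score}, $G(s_1)\ge G(s_0)-2w(\log n)^{-3}$. Hence $s_0,s_1\in[\frac14,\frac34]$.

Put $S(D)=\sum_iW_i(Y_i-\bar m(A))\I\{X_i\in D\}$, and let $A_s^-$ be the lower part of the cut at $s$. Define
\[
\hat\psi(s)=v^{-1}\big(N(A_s^-),N(A),S(A_s^-),S(A)\big),\qquad\psi(s)=\big(s,1,-\tfrac12\beta ws(1-s),0\big),
\]
and $E=\hat\psi-\psi$. Applying \eqref{eq:conc} to $A$, to $A_s^-$ and to the slab between two cuts, we get
\[
\|E(s)\|\le C\sqrt{L/v}\qquad\text{and}\qquad\|E(s)-E(s')\|\le C\big(\sqrt{L|s-s'|/v}+L/v\big).
\]
The function
\[
J(z_1,z_2,z_3,z_4)=\frac{z_1z_4-z_2z_3}{z_2\sqrt{z_1(z_2-z_1)}}
\]
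satisfies $G(s)=J(\psi(s))$ and $\hat G(A,1,s)=|J(\hat\psi(s))|$. Its first and second derivatives are bounded on $[\frac15,\frac45]\times[\frac9{10},\frac{11}{10}]\times[-\beta-1,\beta+1]^2$, which contains all arguments used below. For $s\in[\frac14,\frac34]$ we thus have $|J(\hat\psi(s))-G(s)|\le Cw\sqrt\zeta$, so $J(\hat\psi(s))>0$. The optimality of $s_1$ now implies
\begin{align*}
G(s_0)-G(s_1)&\le\big[J(\hat\psi(s_1))-J(\psi(s_1))\big]-\big[J(\hat\psi(s_0))-J(\psi(s_0))\big]\\
&\le C\|E(s_1)-E(s_0)\|+C\|E(s_0)\|\,\|\psi(s_1)-\psi(s_0)\|\\
&\le Cw\big(\sqrt{\zeta|s_1-s_0|}+\zeta\big).
\end{align*}
With $u=|s_1-\frac12|$ the left side is at least $cwu^2-Cw\zeta$. If $u\ge\sqrt\zeta$, then $|s_1-s_0|\le Cu$ and $\zeta\le\sqrt{\zeta u}$. Therefore $u^2\le C\sqrt{\zeta u}$, that is, $u\le C\zeta^{1/3}$. If $u<\sqrt\zeta$, the claim is immediate.
\end{proof}

\section{Concentration inequalities}\label{sec:conc}

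We use Bernstein's inequality in the following form, see \citet[Chapter~2]{BLM2013}. If $Z_1,\dots,Z_n$ are independent with values in $[0,b]$ and $\mu=\sum_i\E Z_i$, then for all $u>0$
\[
\P\Big(\Big|\sum_iZ_i-\mu\Big|>\sqrt{2b\mu u}+bu\Big)\le2e^{-u}.
\]

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
We have $\P(W_i\ge j)\le\binom rjn^{-j}\le1/j!$, and $Y$ is sub-Gaussian. So both maxima are at most $\log n$ outside an event whose probability is smaller than any power of $n$. Almost surely, no two observations share a coordinate value and none has a coordinate in $n^{-1}\mathbb Z$.

Condition on $W$ with $\max_iW_i\le\log n$. Let $\varphi(y)$ be one of $1$, $\min\{y_+,\log n\}$ and $\min\{y_-,\log n\}$, and put
\[
\Sigma(A)=\sum_iW_i\varphi(Y_i)\I\{X_i\in A\}.
\]
The summands lie in $[0,(\log n)^2]$, and $\E[\Sigma(D)\mid W]\le Cr\,\vol(D)$ for every measurable $D$. Apply Bernstein's inequality with $u=(\log n)^2$ to the $\mathcal O(n^{2p})$ boxes with corners in $n^{-1}\mathbb Z^p$. With the required probability, all of them satisfy
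\[
|\Sigma(A)-\E[\Sigma(A)\mid W]|\le C\Big(\sqrt{v(A)(\log n)^4}+(\log n)^4\Big).
\]
Every box lies between two such boxes whose values of $v$ differ by at most $2p$. Since $\Sigma$ is monotone, the bound extends to all boxes with a larger $C$. The truncation does not affect the observed responses and changes the expectations by at most $n\,\E[|Y|\I\{|Y|>\log n\}]\le1$. This proves \eqref{eq:conc} for large $n$.

For \eqref{eq:score} write $v=v(A)$ and $v_*=\min\{v(A^-),v(A^+)\}$, so that $\sqrt{s(1-s)}\le\sqrt{v_*/v}$. If $v_*\ge16L$, then \eqref{eq:conc} yields
\[
\frac{\sqrt{N(A^-)N(A^+)}}{N(A)}=\sqrt{s(1-s)}\Big(1+\mathcal O\big(\sqrt{L/v_*}\big)\Big),\qquad\bar Y(A^\pm)=\bar m(A^\pm)+\mathcal O\big(\sqrt{L/v_*}\big),
\]
and hence $|\hat G-G|\le C\sqrt{L/v}$. If $v_*<16L\le v$, then the part of smaller volume has $N\le CL$, while $N(A)\ge v/2$. So both scores are at most $C\log n\sqrt{L/v}$. If $v<16L$, both scores are at most $2\log n\le8\log n\sqrt{L/v}$. Since $\sqrt L\log n=o((\log n)^4)$, the proof is complete.
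\end{proof}

\begin{thebibliography}{99}\small

\bibitem[Agarwal et~al.(2022)]{Agarwal2022}
Agarwal, A., Tan, Y.~S., Ronen, O., Singh, C. and Yu, B. (2022). Hierarchical shrinkage: improving the accuracy and interpretability of tree-based models. \emph{Proc. ICML}.

\bibitem[Arlot and Genuer(2014)]{AG2014}
Arlot, S. and Genuer, R. (2014). Analysis of purely random forests bias. arXiv:1407.3939.

\bibitem[Bettinger et~al.(2026)]{BPS2026}
Bettinger, J., Portier, F. and Saumard, A. (2026). Revisiting local regression: shape regularity, uniform rates, and the limits of random splits. arXiv:2606.28641.

\bibitem[Boucheron et~al.(2013)]{BLM2013}
Boucheron, S., Lugosi, G. and Massart, P. (2013). \emph{Concentration Inequalities}. Oxford University Press.

\bibitem[Breiman(2001)]{Breiman2001}
Breiman, L. (2001). Random forests. \emph{Mach. Learn.} 45, 5--32.

\bibitem[Breiman et~al.(1984)]{Breiman1984}
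Breiman, L., Friedman, J., Olshen, R. and Stone, C. (1984). \emph{Classification and Regression Trees}. Wadsworth.

\bibitem[B\"uhlmann and Yu(2002)]{BY2002}
B\"uhlmann, P. and Yu, B. (2002). Analyzing bagging. \emph{Ann. Statist.} 30, 927--961.

\bibitem[Cattaneo et~al.(2022)]{CKT2022}
Cattaneo, M.~D., Klusowski, J.~M. and Tian, P.~M. (2022). On the pointwise behavior of recursive partitioning and its implications for heterogeneous causal effect estimation. arXiv:2211.10805.

\bibitem[Chetverikov et~al.(2026)]{CSW2026}
Chetverikov, D., Shaikh, A. and Wilhelm, D. (2026). Inconsistency of deep random forests. arXiv:2612.06569.

\bibitem[Chi et~al.(2022)]{Chi2022}
Chi, C.-M., Vossler, P., Fan, Y. and Lv, J. (2022). Asymptotic properties of high-dimensional random forests. \emph{Ann. Statist.} 50, 3415--3438.

\bibitem[Klusowski(2021)]{Klusowski2021}
Klusowski, J.~M. (2021). Sharp analysis of a simple model for random forests. \emph{Proc. AISTATS}.

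\bibitem[Klusowski and Tian(2024)]{KT2024}
Klusowski, J.~M. and Tian, P.~M. (2024). Large scale prediction with decision trees. \emph{J. Amer. Statist. Assoc.} 119, 525--537.

\bibitem[Lin and Jeon(2006)]{LinJeon2006}
Lin, Y. and Jeon, Y. (2006). Random forests and adaptive nearest neighbors. \emph{J. Amer. Statist. Assoc.} 101, 578--590.

\bibitem[Mazumder and Wang(2023)]{MW2023}
Mazumder, R. and Wang, H. (2023). On the convergence of CART under sufficient impurity decrease condition. \emph{Adv. Neural Inf. Process. Syst.} 36. arXiv:2310.17114.

\bibitem[Mei et~al.(2026)]{Mei2026}
Mei, T., Fan, Y., Leng, M. and Lv, J. (2026). CART random forests as sequential allocation over random opportunity sets: a stochastic-control theory of ensemble risk. arXiv:2605.26675.

\bibitem[Mourtada et~al.(2020)]{Mourtada2020}
Mourtada, J., Ga\"iffas, S. and Scornet, E. (2020). Minimax optimal rates for Mondrian trees and forests. \emph{Ann. Statist.} 48, 2253--2276.

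\bibitem[Neumeyer et~al.(2025)]{NRT2025}
Neumeyer, N., Rabe, J. and Trabs, M. (2025). Asymptotic confidence bands for centered purely random forests. arXiv:2511.13199.

\bibitem[Peres et~al.(2015)]{PTW2015}
Peres, Y., Talwar, K. and Wieder, U. (2015). Graphical balanced allocations and the $(1+\beta)$-choice process. \emph{Random Structures Algorithms} 47, 760--775.

\bibitem[Scornet et~al.(2015)]{Scornet2015}
Scornet, E., Biau, G. and Vert, J.-P. (2015). Consistency of random forests. \emph{Ann. Statist.} 43, 1716--1741.

\bibitem[Stone(1982)]{Stone1982}
Stone, C.~J. (1982). Optimal global rates of convergence for nonparametric regression. \emph{Ann. Statist.} 10, 1040--1053.

\bibitem[Stone(1985)]{Stone1985}
Stone, C.~J. (1985). Additive regression and other nonparametric models. \emph{Ann. Statist.} 13, 689--705.

\bibitem[Tan et~al.(2022)]{Tan2022}
Tan, Y.~S., Agarwal, A. and Yu, B. (2022). A cautionary tale on fitting decision trees to data from additive models: generalization lower bounds. \emph{Proc. AISTATS}. arXiv:2110.09626.

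\bibitem[Tan et~al.(2024)]{TKB2024}
Tan, Y.~S., Klusowski, J.~M. and Balasubramanian, K. (2024). Statistical-computational trade-offs for recursive adaptive partitioning estimators. arXiv:2411.04394.

\bibitem[Wager and Walther(2015)]{WW2015}
Wager, S. and Walther, G. (2015). Adaptive concentration of regression trees, with application to random forests. arXiv:1503.06388.

\bibitem[Zhang et~al.(2024)]{ZJB2024}
Zhang, Y., Ji, W. and Bradic, J. (2024). Adaptive split balancing for optimal random forest. arXiv:2402.11228.

\end{thebibliography}

\end{document}
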